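\documentclass[reqno,10pt]{amsart}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,enumerate,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
\newcommand{\cP}{\mathcal P}
\newcommand{\cK}{\mathcal K}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\sM}{\mathsf M}
\newcommand{\sX}{\mathsf X}
\newcommand{\bg}{\mathbf g}
\newcommand{\jp}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Failure of Landau Damping for Smooth Small Data]{Infinitely Many Time Mirrors and\\ the Failure of Landau Damping for Smooth Small Data}
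\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that nonlinear Landau damping is false in every Sobolev topology. Near a fixed analytic Penrose-stable equilibrium of the Vlasov--Poisson system on $\T^3\times\R^3$, such as a Maxwellian, we construct nonnegative $C^\infty$ solutions whose initial perturbation has arbitrarily small size $\epsilon$ in any prescribed weighted Sobolev norm, and whose electric field satisfies
\[
\limsup_{t\to\infty}\|E(t)\|_{L^2}\geq c\epsilon .
\]
The same pulse of the field returns infinitely often, with no loss of amplitude. The distribution has no weak limit, and its profile does not scatter and is unbounded in $H^s$ for every $s>0$. Each return is caused by a self-generated kick which reverses phase mixing.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We study the confined Vlasov--Poisson system on $\T^3_x\times\R^3_v$, where $\T=\R/2\pi\Z$:
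\begin{equation}\label{VP}
\pa_tF+v\cdot\na_xF+E\cdot\na_vF=0,\qquad E=\cN\rho[F],\qquad \rho[F]=\int F\,dv .
\end{equation}
The operator $\cN=\na\Delta^{-1}$ discards the spatial mean. The \emph{profile} of $F$ is the function $F(t,z+vt,v)$.

\subsection{Landau damping, regularity, and plasma echoes}
Mouhot and Villani \cite{MV} proved that the field of a small analytic perturbation of a stable homogeneous equilibrium tends to zero and that its profile converges. The theorem holds in Gevrey classes of order less than $3$ \cite{BMM,GNR} and at the endpoint $3$ \cite{IPWW}. In the opposite direction, Lin and Zeng \cite{LZ} found undamped BGK waves arbitrarily close to equilibrium in $H^s$ for $s<3/2$, and showed that there are none for $s>3/2$.

Between these two ranges the obstacle is the plasma echo \cite{GOM}. Bedrossian \cite{B} constructed arbitrarily long finite chains of echoes from Sobolev data. Zillinger \cite{Z} identified Gevrey-3 as the threshold for the equation linearized around a small wave. Grenier, Nguyen and Rodnianski \cite{GNR2} gave special solutions with infinitely many echoes which nevertheless damp. Zhao and Zi \cite{ZZ} proved norm inflation by echoes in the presence of weak collisions.

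The closest result is that of Luo \cite{Luo}. By inserting infinitely many echo cascades at separated scales, Luo obtains a solution with data of size $\epsilon$ and Gevrey-3 radius $\epsilon^{1/3}$ whose profile diverges in $H^{1000}$. That solution still scatters in $H^{18}$, and its field tends to zero. To our knowledge it has remained open whether the field of a small, highly regular perturbation can fail to decay. We show that it can.

\subsection{Main result and its interpretation}
Let $f^0(v)\geq0$ be a nonzero Schwartz function. We assume the stability condition of \cite{MV,BMM}: for some $\lambda_0,\kappa_0>0$,
\begin{equation}\label{Penrose}
\sum_{|\alpha|\leq2}\|e^{\lambda_0\jp{\na}}(v^\alpha f^0)\|_{L^2}<\infty,\qquad
\inf_{k\in\Z^3\setminus0,\ \Re\zeta<\lambda_0|k|}\Big|1+\int_0^\infty t\,\widehat{f^0}(kt)e^{\zeta t}dt\Big|\geq\kappa_0 .
\end{equation}
Every Maxwellian satisfies it. Fix an integer $N\geq10$, as large as desired, and put
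\[
\|h\|_m=\max_{|\alpha|\leq m}\ \sup_{x,v}\ \jp v^N|\pa_{x,v}^\alpha h| .
\]

\begin{thm}[Failure of Landau damping]\label{T1}
There are $\epsilon_0,c,C>0$, depending only on $f^0$ and $N$, such that for each $0<\epsilon<\epsilon_0$ the system \eqref{VP} has a smooth solution $F\geq0$ on $[0,\infty)$ with
\[
\iint(F(0)-f^0)\,dxdv=0,\qquad \|F(0)-f^0\|_N\leq C\epsilon,\qquad
\limsup_{t\to\infty}\|E(t)\|_{L^2}\geq c\epsilon .
\]
More precisely, there are a solution $G$ with analytic data, whose field $E_G$ decays exponentially as $t\to\pm\infty$, and times $\tau_j\to\infty$ such that
\[
\sup_{|t|\leq j}\|E(\tau_j+t)-E_G(t)\|_{C^j}\longrightarrow0 .
\]
For any $m$ and $\delta>0$ one can also arrange that $\|F(0)-G(0)\|_m\leq\delta$.
\end{thm}

\begin{cor}\label{C1}
The solution $F(t)$ has no limit in the sense of distributions, and the profile $f$ of $F-f^0$ has no limit in $L^q$ for any $1\leq q\leq\infty$. There are times $t_j\to\infty$ such that $\|f(t_j)\|_{H^s}\geq c_s\,t_j^s$, with $c_s>0$, for every $s>0$.
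\end{cor}

\begin{rmk}
The lower bound for $E$ has the order of the initial perturbation. The last sentence of the theorem says that an analytic datum for which damping holds is a $C^\infty$ limit of data for which it fails.
\end{rmk}

\begin{rmk}[What is not proved]
Our data are $C^\infty$ with polynomial tails in $v$, and we obtain no Gevrey bound for them. Thus Theorem \ref{T1} gives a much stronger instability than \cite{Luo}, but in a larger class of data, and it does not contain that result. We do not know whether non-decay occurs in every Gevrey class of order greater than $3$. The proof uses three space dimensions.
\end{rmk}

\subsection{The time mirror and new ingredients}
Here is the heuristic picture. After phase mixing, $F\approx g(x_1-v_1t,v)$. Suppose that at a late time $T$ each particle receives the kick $v_1\mapsto v_1+\psi(x)/T$. To leading order $F$ becomes $g(x_1+\psi-v_1T,v)$. If $\psi\equiv-2x_1$ modulo $2\pi$, this is the reflection of $F$ in $x_1$. For \eqref{VP} reflection amounts to time reversal, so the initial pulse returns at time $2T$. The kick responsible for it has size only $1/T$.

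Three ingredients turn this into a proof.
\begin{enumerate}[(i)]
\item The sawtooth $\psi$ is discontinuous, and smoothing it leaves debris that would cause uncontrolled echoes. We use a smooth kick whose debris has a nonzero transverse frequency and never produces any density.
\item The kick must be generated by the plasma. We produce it from small low-frequency data by a network of echoes, tuned to all orders in $1/T$.
\item Echo chains amplify errors faster than any power of $T$. We remove the remaining error by a shadowing argument, in which the beat of a fast field against a weak fast beam supplies any prescribed slowly varying charge.
\end{enumerate}

Amplification by a chain of echoes on a persistent wave is taken from \cite{B,Z,Luo}, and the insertion of infinitely many events at separated scales from \cite{Luo}. Our final-state argument follows Caglioti and Maffei \cite{CM}. Time reversal by kicks has been proposed for matter waves \cite{MGS}. Ingredient (iii) is in the spirit of control theory, where quadratic interactions \cite{AS} and fast particles \cite{Gl} are familiar tools; here there is no external control.

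\subsection{Notation and conventions}
We write $x=(x_1,x^\perp)$, and similarly for velocities and frequencies. We set
\[
\widehat F(k,\xi)=(2\pi)^{-3}\iint Fe^{-ik\cdot x-i\xi\cdot v}dxdv,\qquad L_E=\pa_t+v\cdot\na_x+E\cdot\na_v .
\]
Let $\cX$ be the closure of the Schwartz class for the family of norms $\|\cdot\|_m$. All our distribution functions lie in $f^\epsilon+\cX$, where
\[
f^\epsilon=(1-\epsilon)f^0+\epsilon c_N\jp v^{-N}
\]
and $c_N>0$ is chosen so that $f^\epsilon$ has the mass of $f^0$. Note that $\na f^\epsilon\in\cX$. The \emph{marginal} and a right inverse of it are
\[
\sM F=(2\pi)^{-2}\iint F\,dx^\perp dv^\perp,\qquad
\sX u=u(x_1,v_1)\jp{v_1}^{-2}w(v^\perp/\jp{v_1}),
\]
where $w\in C_c^\infty(\R^2)$ has integral one. Functions of $(x_1,v_1)$ are measured with the weight $\jp{v_1}^{N-2}$, so both maps are continuous.

A field is \emph{axial} if it has the form $E_1(t,x_1)e_1$. A function $F(x,v)$ is \emph{outgoing} if $\widehat F(k,\xi)=0$ whenever $k^\perp\neq0$ and $\xi^\perp=\sigma k^\perp$ for some $\sigma\geq0$.

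\subsection{The single-mirror step}
Choose a real Schwartz function $h_*(v)$ with $|h_*|\leq\frac12c_N\jp v^{-N}$, such that $\widehat h_*$ has compact support in $\{1<|\xi_1|<2\}$ and does not vanish identically on the $\xi_1$-axis. The reference solution $G$ has the datum
\begin{equation}\label{G0}
G(0)=f^\epsilon(v)+\epsilon h_*(v)\cos x_1 .
\end{equation}
We say that a smooth solution $F$ on $[0,\infty)$ \emph{repeats $G$ with centre $\tau$ from time $t_0$} if
\[
E(t)=E_G(t-\tau),\qquad \sM F(t)=\sM G(t-\tau)\qquad\text{for all }t\geq t_0 .
\]

\begin{prop}\label{step}
Let $F$ repeat $G$ with centre $\tau$ from some time. For all $t_*,m$ and $\delta>0$ there is a solution $F'$ which repeats $G$ with a centre $\tau'$ from a time $t_0'$, where $t_*\leq t_0'\leq\tau'-t_*$, and which satisfies $\sup_{0\leq t\leq t_*}\|F'(t)-F(t)\|_m\leq\delta$.
\end{prop}

\subsection{Organization of the paper}
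Section 2 treats the reference solution. Section 3 prepares $F$ and develops a calculus of wave packets. Section 4 constructs the mirror. Section 5 generates it from the initial data, which gives an approximate solution. Section 6 turns that into an exact solution, and Section 7 carries out the iteration.

\section{The reference pulse and its final-state problem}

\subsection{Linear transport}
We use the following standard consequences of the method of characteristics.
\begin{enumerate}[(T1)]
\item Solutions of $L_Eu=h$ are controlled in $\|\cdot\|_m$ by the data, the source, $\int\|E\|_\infty dt$ and the derivatives of the flow up to order $m$. On an interval $J$ these derivatives are bounded polynomially in $|J|$ and $\sup\|E\|_{C^m}$, provided that $|J|\int_J\|\na E\|_\infty dt$, or $\int_J\jp{t-\tau}^2\|\na E\|_\infty dt$ for some $\tau\in J$, is bounded. This is Gr\"onwall's lemma in the variables $((x-vt)/|J|,v)$ or $(x-v(t-\tau),v)$.
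\item Time derivatives obey the same bounds, since $L_E\pa_tu=\pa_th-\pa_tE\cdot\na_vu$.
\item An axial field conserves the transverse frequencies $(k^\perp,\eta^\perp)$ of the profile, and $\sM F$ solves a closed transport equation. In particular, if $F(t_1)$ is outgoing, then $\rho[F]=\rho[\sM F]$ for $t\geq t_1$. Likewise, a gradient field with wave vectors orthogonal to $\nu$ conserves $(k\cdot\nu,\eta\cdot\nu)$.
\item If $E$ decays exponentially in every $C^m$, then profiles converge exponentially as $t\to\infty$. The solution depends continuously on its limiting profile and on $E$.
\item If $F$ solves \eqref{VP} on a compact interval, data close to $F(t)$ in $\cX$ at one time generate a smooth solution which is close to $F$ on the whole interval.
\end{enumerate}

\subsection{The reference solution}
\begin{lem}\label{ref}
For small $\epsilon$, the solution $G$ is global, $E_G$ is axial, and $G(-t,-x,v)=G(t,x,v)$. There is $a>0$, independent of $\epsilon$, such that
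\[
\|E_G(t)\|_{C^m}\leq C_m\epsilon e^{-2a|t|},\qquad \sup_{0\le t\le2}\|E_G(t)\|_{L^2}\geq c\epsilon .
\]
The profile of $\sM G$ converges to $g(z,v_1)=\sum_pg_p(v_1)e^{ipz}$ as $t\to+\infty$ and to $g(-z,v_1)$ as $t\to-\infty$. Moreover $g-\sM f^0=O(\epsilon)$ in each weighted norm, and $g-g_0$ is a Schwartz function.
\end{lem}

\begin{proof}
By \cite[Theorem 1]{BMM} with $s=1$, under \eqref{Penrose} a mean-zero perturbation $h$ with $\sum_{|\alpha|\le2}\|e^{\lambda'\jp\na}(v^\alpha h)\|_{L^2}\lesssim\epsilon$, where $0<\lambda'<\lambda_0$, generates a global solution whose density perturbation is $O(\epsilon e^{-2at})$ in every $C^m$. This applies to \eqref{G0} with $\lambda'<\min(1,\lambda_0)$. The symmetry follows from uniqueness, and the convergence of the profile from (T4). For $0\le t\leq2$, Duhamel's formula gives
\[
\widehat\rho(t,e_1)=\tfrac\epsilon2\widehat h_*(te_1)+O\big(\sup\nolimits_{[0,2]}\|E_G\|_\infty\big).
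\]
This yields the lower bound in $L^\infty$, and then in $L^2$ by interpolation.

For $|t|\leq1$ the free density of \eqref{G0} is constant, so $E_G=0$ there and $\pa_t^nG(0)\in\cX$ for all $n\geq1$. Suppose that $\pa_t^iE_G$ decays exponentially in every $C^m$ for $i\leq n$. By (T2), the profiles of $\pa_t^iG$, $i\leq n$, are bounded in every norm. The equations of mass and momentum express $\pa_t^2E_G$ through moments of order at most two, so $\pa_t^{n+2}E_G$ is bounded. By interpolation $\pa_t^{n+1}E_G$ decays exponentially, and the induction continues. The profile of $\pa_t^n\sM G$ tends to $(-v_1\pa_z)^ng$, which is therefore bounded in every norm. Hence $g-g_0$ is Schwartz.
\end{proof}

\subsection{Perturbing the final state}
\begin{lem}\label{final}
Fix $t_0\geq0$. Let $g'=g_0'(v_1)+\sum_{p\neq0}\omega_pg_pe^{ipz}$ be real. If $\sup_p|\omega_p-1|$ is small and $g_0'$ is close to $g_0$, the one-dimensional system has a solution on $[t_0,\infty)$ with limiting profile $g'$. Its field $E'$ satisfies
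\[
\sup_{t\geq t_0}e^{at}\|E'-E_G\|_{C^m}\to0\quad\text{for every $m$, as }\ \sup_p|\omega_p-1|\to0,\ g_0'\to g_0 .
\]
The norms $\sup e^{at}\|E'\|_{C^m}$ and all space-time derivatives of $E'$ are bounded in terms of the norms of $g'$.
\end{lem}

\begin{proof}
Let $Y^m$ have the norm $\sup_{t\geq t_\sharp}e^{at}\|E\|_{C^m}$. Given $E\in Y^m$, let $f[E]$ be the profile transported by $E$ with limit $g'$. By Duhamel's formula, Poisson's equation reads
\[
E+\mathcal V_{f[E]}E=E_{g'},\qquad
\mathcal V_fE=\Pi_0\int_0^\infty\!\sigma\!\int E(t+\sigma,x+v\sigma)f(t+\sigma,x-vt,v)\,dvd\sigma .
\]
Here $\Pi_0$ removes the mean and $E_{g'}$ is the field of $g'(x-vt,v)$. The equation for $G$ shows that $E_g\in Y^m$ for all $m$. Since $E_{g'}$ is obtained from $E_g$ by the multiplier $\omega_p$, it is close to $E_g$ in each $Y^m$.

On the mode $k$, the operator $\mathcal V_{\sM f^0}$ is a convolution whose kernel has $L^1$ norm $O(k^{-2})$. By \eqref{Penrose} and the Paley--Wiener theorem the resolvent kernel has the same bound. So $1+\mathcal V_{\sM f^0}$ has an inverse on $Y^m$, with norm depending only on $f^0$.

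On bounded sets of $Y^m$ we have $f[E]-g'=O(t^Ce^{-at})$ in the norm of order $m$. In the norm of order zero, $f[E]-f[\tilde E]=O(t^Ce^{-at})\|E-\tilde E\|_{Y^0}$. Hence, for large $t_\sharp$,
\[
\|\mathcal V_{f[E]-\sM f^0}E\|_{Y^m}\leq C\epsilon a^{-2}\|E\|_{Y^m}+C_m\|E\|_{Y^{m-1}},
\]
with $C$ independent of $m$ and no second term if $m=0$. The left-hand expression also has Lipschitz constant $O(\epsilon a^{-2})$ in $Y^0$. We obtain a contraction in $Y^0$ on a set $\{\|E\|_{Y^j}\leq A_j,\ j\leq m\}$, with $A_j$ chosen successively. The fixed point is independent of $m$ by uniqueness, and it is continuous in $g'$ in $Y^0$. Interpolation and (T5) give the assertions on $[t_0,\infty)$. For time derivatives, repeat the induction in Lemma \ref{ref}, starting at $t=\infty$ from the profiles $(-v_1\pa_z)^ng'$.
\end{proof}

\section{Wave packets and pulses}

\subsection{Preparation of the solution}
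Let $F$ be as in Proposition \ref{step}, and translate time so that $\tau=0$. For large times $F$ is transported by $E_G$, and it has a limiting profile $\bg$ with $\sM\bg=g$.

\begin{lem}\label{prep}
We may assume that $F$ repeats $G$ from a time $t_0\geq\max(t_*,10)$ and that
\[
\bg=\bg_0(v)+\sum_{p\neq0}\bg_p(v)e^{ipz_1}+\bg^o(z,v),
\]
where the last two terms are Schwartz functions. Moreover, $\bg^o$ has finitely many spatial modes, all with $k^\perp\neq0$, and $|\eta^\perp|<t_0$ on its Fourier support.
\end{lem}

\begin{proof}
Apply a smooth cutoff to $|k^\perp|,|\eta^\perp|\leq R$ to the part of $\bg$ with $k^\perp\neq0$. By (T3) this part still has no density, and for large $R$ the change is small. Now increase $t_0$ so that $t_0>\max(2R,t_*,10)$. Approximate this part by a Schwartz function with finitely many modes and with $|\eta^\perp|\leq2R$. Approximate $\sum_{p\ne0}\bg_pe^{ipz_1}$ by a Schwartz function too, and restore its marginal with $\sX$; the result is Schwartz by Lemma \ref{ref}. By (T3) we still have a solution for $t\geq t_0$, and (T4), (T5) extend it to earlier times with an arbitrarily small change.
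\end{proof}

Choose $\nu=(0,L_0,-1)$, with $L_0$ a large integer, so that $k\cdot\nu\neq0$ for every mode of $\bg^o$. The plane $\cP=\nu^\perp$ meets $\Z^3$ in $\Z e_1+\Z e_*$, where $e_*=(0,1,L_0)$. The mirror will have its wave vectors in $\cP$.

\subsection{Asymptotic conventions}
Let $T\to\infty$. A quantity is \emph{tame} if it is $O(T^\varkappa)$ for every $\varkappa>0$. A family of functions is tame if each of its seminorms is: the norms $\|\cdot\|_m$ in general, and the Schwartz seminorms when we call it Schwartz. We write $\cO(\mu)$ for $\mu$ times a tame object, and call $\cO(T^{-\infty})$ \emph{negligible}. A \emph{tame sum} has a tame number of terms, with uniform bounds.

A tame smooth function can be truncated to a tame number of Fourier modes with a negligible error. Indeed, truncation at $T^\varkappa$ works for each $\varkappa$, and we let $\varkappa\to0$ slowly. The same holds for cutting off a tame Schwartz function to a tame ball. We make such changes without comment. Complex terms are always accompanied by their conjugates.

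A \emph{packet} of frequency $(k,\eta)$ is a profile $u(v)e^{i(k\cdot z+\eta\cdot v)}$, where $k$ and $\eta/T$ are tame integer vectors. Its density is $e^{ik\cdot x}\widehat u(kt-\eta)$. If the envelope $u$ is tame, this is negligible when $|kt-\eta|\geq T^{1/2}$, hence at all times if $k\wedge\eta\neq0$. The packet is \emph{resonant at $\tau$} if $k\neq0$ and $\eta=k\tau$.

A \emph{pulse} at time $\tau$, of frequency $(k,k\tau)$ and \emph{strength} $\mathsf s$, is a field $\na(\varphi(t-\tau)e^{ik\cdot x})$ with $k$ tame and $T\varphi=\cO(\mathsf s)$ Schwartz.

\subsection{The action of a pulse}
Let $E$ be a real tame sum of pulses at one time $\tau$, of strength $\mathsf s\leq1$. Put $\sigma=t-\tau$ and $y=x-v\sigma$. An incoming packet becomes $u(v)e^{ik\cdot y}e^{i\xi\cdot v}$ with $\xi=\eta-k\tau$. It evolves under $L_E$ into $A(\sigma,y,v)e^{i\xi\cdot v}$, where
\begin{equation}\label{A}
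\pa_\sigma A=-E(\tau+\sigma,y+v\sigma)\cdot(i\xi+\na_v-\sigma\na_y)A .
\end{equation}

\begin{lem}\label{pulse}
Let $u$ be tame.
\begin{enumerate}[(a)]
\item We have $A=ue^{ik\cdot y}\exp\big(-i\xi\cdot\int_{-\infty}^\sigma E(\tau+s,y+vs)ds\big)+\cO(\mathsf s/T)$. Up to $\cO(T^{-M})$, for any $M$, the amplitude $A$ is obtained from $ue^{ik\cdot y}$ by a differential operator with tame coefficients.
\item If $\mathsf s\leq T^{-1/4}$ or $\xi=0$, the Duhamel series of \eqref{A} is asymptotic. Each factor adds the frequency of one pulse and contributes $\cO(\mathsf s)$, or $\cO(\mathsf s/T)$ if $\xi=0$.
\item Consider a term of this series in which the wave vectors of the pulses have sum $k'\neq0$. At $\sigma=+\infty$ its bound is unchanged on multiplication by any power of $k'\cdot v$.
\item If $\xi=0$ and $(k\cdot v)^nu$ is tame for all $n$, the density of each term is a Fourier mode in $x$ times a Schwartz function of $\sigma$, of the size given in (b).
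\end{enumerate}
\end{lem}

\begin{proof}
The exponential in (a) has modulus one and tame derivatives. After division by it, \eqref{A} becomes a first-order equation whose coefficients are $\cO(\mathsf s/T)$ and Schwartz in $\sigma$. Iterating Duhamel's formula gives (a). Part (b) is read off from \eqref{A}.

A term of the series is an integral over $\sigma_1<\dots<\sigma_j<\sigma$ of $\prod\varphi_i(\sigma_i)e^{ik_i\cdot v\sigma_i}$, times polynomials in the $\sigma_i$ and derivatives of $u$. If $\sigma=\infty$, a common translation of the $\sigma_i$ preserves the domain and multiplies the phase by an exponential of frequency $k'\cdot v$. Integration by parts in this direction gives (c).

For (d), the density is the $v$-integral of such a term against $e^{-i(k+k')\cdot v\sigma}$. Integration by parts in $v$ gives rapid decay in $\sigma$ when $k+k'\ne0$; the spatial mean will play no role and is disregarded. After the substitution $\sigma_i=\sigma-\sigma_i'$, a derivative in $\sigma$ either falls on the $\varphi_i$ and the polynomials, or produces the factor $k\cdot v$. This gives smoothness.
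\end{proof}

\section{The mirror}

Fix a small $\theta>0$ and a large integer $M$. Choose a tame $K$ such that the wave $\sum_{p\neq0}\bg_pe^{ipz_1}$ may be truncated to $|p|\leq K$ and $|v|\leq K$.

\subsection{A smooth kick which reflects on average}
\begin{lem}\label{kick}
There are real numbers $c_p=c_{-p}$, $p\neq0$, independent of $T$, with $c_p\geq1-2\theta$ and $\sup_pc_p<1$, and there is a real tame trigonometric polynomial $\psi(x_1,y)$ on $\T^2$, with the following properties. All modes $(n_1,n_2)$ of $\psi$ have $n_1n_2\neq0$, and
\[
\frac1{2\pi}\int_\T e^{ip\psi(x_1,y)}dy-c_pe^{-2ipx_1}\quad\text{is negligible for }0<|p|\leq K .
\]
\end{lem}

\begin{proof}
Let $S$ be smooth, odd and $2\pi$-periodic, with $S(u)=-u$ for $|u|\leq\pi(1-\theta)$. Put $\Theta(u)=u+S(u)$, and let $c_p$ be the mean of $e^{ip\Theta}$. It is real and at least $1-2\theta$. It is less than $1$ because $\Theta$ is not constant. It stays away from $1$ as $|p|\to\infty$, because an interval on which $\Theta'\neq0$ contributes $o(1)$.

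Next we construct a function which is equidistributed modulo $2\pi$ to high order, using the positive weight of Clenshaw--Curtis quadrature \cite{CC}. Let $K_1$ be tame and so large that the modes of $S$ and $e^{ip\Theta}$, $|p|\le K$, beyond $K_1$ are negligible. Let $J=\lceil10K_1+\log^2T\rceil$. The function
\[
w_J(\vartheta)=1-2\sum_{j=1}^J\frac{\cos2j\vartheta}{4j^2-1}\ \geq\ \frac1{2J+1}
\]
is a Fourier partial sum of $\frac\pi2|\sin\vartheta|$. So $y=\int_0^\vartheta w_J$ is a diffeomorphism of $\T$ with tame inverse. Put $\beta(y)=\pi\cos\vartheta(y)$. For every polynomial $h$ of degree at most $2J$,
\[
\int_\T h(\beta(y))dy=\int_\T h(\pi\cos\vartheta)\tfrac\pi2|\sin\vartheta|d\vartheta=\int_{-\pi}^\pi h(u)du .
\]
Thus $\beta$ has mean zero, and by Taylor's formula the mean of $e^{ij\beta}$ is negligible for $0<|j|\leq K_1$.

Set $\Psi(x_1,y)=\beta(y)+S(2x_1+\beta(y))$, so that $2x_1+\Psi=\Theta(2x_1+\beta)$. Up to negligible errors, the $y$-average of $e^{ip\Psi}$ is $c_pe^{-2ipx_1}$ and that of $\Psi$ is zero. Truncate $\Psi$ to degree less than a tame integer $K_2$, and delete its $y$-average. Then $\psi(x_1,y)=\Psi(x_1,y+K_2x_1)$ has all the required properties.
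\end{proof}

From now on $\psi$ denotes the function $\psi(x_1,e_*\cdot x)$ on $\T^3$. It equals $\pa_1\phi$ for a tame trigonometric polynomial $\phi$ whose modes lie in $\cP$ and off the $e_1$-axis. Fix a real Schwartz function $\chi$ with $\widehat\chi=1$ on $[-1,1]$.

\subsection{The charge that produces the kick}
In the rest of this section $\sigma=t-T$ and $y=x-v\sigma$.

\begin{lem}\label{charge}
There are a tame sum $E^{\rm II}$ of pulses at time $T$, of strength $1$ and with wave vectors in $\cP$, and a tame sum
\[
H=h_0(v)+\sum_{k\in\cP\setminus0}h_k(v)e^{ik\cdot y},\qquad h_0=\bg_0+\cO(T^{-1}),\quad h_k=\cO(T^{-1})\text{ Schwartz},
\]
with the following properties. The solution of $L_{E^{\rm II}}F=0$ with incoming state $H$ has field $E^{\rm II}+\cO(T^{-M})$, and its marginal after the pulse is $g_0+\cO(T^{-M})$. Moreover
\begin{equation}\label{impulse}
T\int_\R E^{\rm II}_1(T+s,y+vs)ds=\psi(y)+\cO(T^{-1})\qquad\text{for }|v|\leq K .
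\end{equation}
\end{lem}

\begin{proof}
Start with $H=\bg_0$ and $E=T^{-1}R\chi(R\sigma)\na\phi$. Here $R$ is tame and at least $K|k|$ for every mode $k$ of $\phi$, so \eqref{impulse} holds exactly. All packets have $\xi=0$.

There are two kinds of errors. The first is $\na\cdot E-\rho$, whose nonzero modes $d_k(\sigma)$ are Schwartz by Lemma \ref{pulse}(d). The second is the difference $\sum e_j(v_1)e^{ijy_1}$ between the final marginal and $g_0$. For $j\neq0$, $e_j$ is Schwartz by Lemma \ref{pulse}(c). Suppose that all errors are $\cO(\mu)$; initially $\mu=T^{-1}$. We correct them as follows.

If $k^\perp\neq0$, add to $h_k$ a Schwartz function with free density $d_k$. We take the product of $\frac{|k|}{2\pi}\int d_k(s)e^{ik\cdot vs}ds$ and a bump function of integral one on the plane orthogonal to $k$.

If $k=je_1\neq0$, solve
\[
q(\sigma)+\int_0^\infty s\,\widehat g_0(-js)\,q(\sigma+s)ds=-d_k(\sigma)-\widehat e_j(j\sigma).
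\]
The symbol of this convolution operator has bounded derivatives. It has modulus at least $\kappa_0/2$, by \eqref{Penrose} and Lemma \ref{ref}. So $q=\cO(\mu)$ is Schwartz. Add the axial pulse $(ij)^{-1}q(\sigma)e^{ijx_1}e_1$ to $E$, and add
\[
\sX\Big(-e_j+(ij)^{-1}\pa_{v_1}g_0\int q(s)e^{ijv_1s}ds\Big)
\]
to $h_k$. In the equation linearized at $\bg_0$, these additions change the final marginal by $-e_j$ and change $\na\cdot E-\rho$ by $-d_k$.

Finally, subtract $\sX e_0$ from $h_0$.

Every other new term contains one more pulse or one more factor $h_0-\bg_0$. So the new errors are $\cO(\mu/T)$, and $M$ rounds suffice. Since $\phi$ has no axial modes, the errors with $k=je_1$ are $\cO(T^{-2})$ already in the first round. The added pulses thus have strength $T^{-1}$, and \eqref{impulse} persists.
\end{proof}

\subsection{Exact reflection of the main wave}
Note that $e^{ipz_1}=e^{ipy_1}e^{-ipTv_1}$. Let $\mathbb A$ denote the average over $y^\perp$.

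\begin{lem}\label{reflect}
There is a tame $K'$ with the following property. Let $W_p=\bg_p/c_p+\cO(T^{-1})$, for $0<|p|\leq K$, be supported in $|v|\leq K$. Then there are $D_p(y,v)=\cO(T^{-1})$, supported in $|v|\leq K$ and with modes in $\{k\in\cP:k^\perp\neq0,\ |k|\leq K'\}$, such that $E^{\rm II}$ maps the incoming state $(W_pe^{ipy_1}+D_p)e^{-ipTv_1}$ to a state whose $y^\perp$-average is
\begin{equation}\label{refl}
\bg_pe^{-ipy_1}e^{-ipTv_1}+\cO(T^{-M})=\bg_pe^{-ip(x_1-v_1(t-2T))}+\cO(T^{-M}).
\end{equation}
\end{lem}

\begin{proof}
By Lemma \ref{pulse}(a) with $\xi=-pTe_1$ and by \eqref{impulse}, the pulse acts on amplitudes supported in $|v|\le K$ as a differential operator $\mathcal S_p=e^{ip\psi}+\cO(T^{-1})$, up to $\cO(T^{-M})$. By Lemma \ref{kick},
\[
e_p:=\bg_pe^{-ipy_1}-\mathbb A\mathcal S_p(W_pe^{ipy_1})=\cO(T^{-1}).
\]
Put $m_p=\mathbb Ae^{ip\psi}$. For a function $U(y_1,v)$ define
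\[
\mathcal R_pU=U\,\frac{e^{-ip\psi}-\overline{m_p}}{1-|m_p|^2} .
\]
The denominator is bounded below because $\sup c_p<1$. We have $\mathbb A\mathcal R_p=0$ and $\mathbb Ae^{ip\psi}\mathcal R_p=1$. Hence $D_p=\mathcal R_p\sum_{j<M}(1-\mathbb A\mathcal S_p\mathcal R_p)^je_p$ gives \eqref{refl}.

This $D_p$ is a combination of finitely many $v$-derivatives of $W_p$ and $\bg_p$, with tame coefficients that do not depend on $W_p$. Truncating the coefficients in $y$ gives a bound $K'$ independent of $W_p$.
\end{proof}

\section{Generating the mirror by echoes}

The goal of this section is the following approximate solution. Put $t_1=3T/2$ and $I=[t_0,t_1]$.

\begin{prop}\label{approx}
Given $m$ and $\delta>0$, there are real smooth pairs $(E^a,F^a)$ on $I$, defined for large $T$, with $L_{E^a}F^a=0$ and the following properties.
\begin{enumerate}[\rm({A}1)]
\item $E^a$ is a gradient and a trigonometric polynomial of degree at most $T$. It vanishes on $[t_1-1,t_1]$.
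\item Every space-time derivative of $E^a$, every derivative of its flow in $(x,v)$, and every norm $\|\pa_t^nF^a\|_j$ is bounded by a power of $T$.
\item $E^a-\cN\rho[F^a]$ is negligible in every $C^j$, uniformly on $I$. There is a negligible $F^{\rm err}\in\cX$ such that $F^a(t_1)+F^{\rm err}$ is outgoing and has marginal $\sM G(-T/2)$.
\item $\|F^a(t_0)-F(t_0)\|_m\leq\delta$.
\end{enumerate}
\end{prop}

\subsection{Choice of frequencies}
Enlarge $K'$ so that the $h_k$ with $k\neq0$ may be truncated to $|k|,|v|\leq K'$. The packets of $H-h_0$ and of $D_pe^{-ipTv_1}$ then have frequencies in
\[
\mathcal F=\big\{(k,T(k-pe_1)):\ k\in\cP\cap\Z^3,\ |k|\leq K',\ |p|\leq K,\ \text{and either }k^\perp\neq0\text{ or }p=0\neq k\big\}.
\]
Such a packet has negligible density for $t\leq T/2$. Let $\mathcal F_0$ consist of the frequencies $(pe_1,0)$ with $|p|\leq K$, and $(k,0)$ with $k$ a mode of $\bg^o$.

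To each pair $\pm(k_*,Tn_*)\in\mathcal F$ we attach two indices $r,r'$, called \emph{rays}, and integer vectors with $q_r+q_{r'}=n_*$. Note that $n_*\neq0$. We require that all the $q_r$ lie outside $\cP$, are pairwise nonparallel, are not parallel to a mode of $\bg^o$, and satisfy $q_{r'}\cdot n_*\neq0$. These conditions say that a tame number of nonzero polynomials of degree at most two do not vanish. So the $q_r$ can be chosen of tame size.

Let $B$ be a constant, to be fixed in terms of $M$, and let $B'=2B+1$. For positive integers $Q_r$ put
\[
\ell_r=Q_rq_r,\qquad T_r=T/Q_r,\qquad \mathbf a_r=(\ell_r,Tq_r),\qquad \mathbf b_r=(B'\ell_r,0).
\]
We consider the frequencies
\begin{equation}\label{freq}
(k,\eta)=\gamma_*+\sum_r(i_r\mathbf a_r+j_r\mathbf b_r),\qquad \gamma_*\in\mathcal F\cup\mathcal F_0,\quad\sum_r(|i_r|+|j_r|)\leq B .
\end{equation}
The ray $r$ is \emph{active} if $(i_r,j_r)\neq0$.

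\begin{lem}\label{generic}
There are tame $Q_r$ such that every frequency \eqref{freq} with an active ray satisfies:
\begin{enumerate}[(a)]
\item $k\cdot\nu\neq0$ and $|\eta\cdot\nu|\leq\frac T4|k\cdot\nu|$;
\item if $\eta\neq0$ and $k\wedge\eta=0$, then $\gamma_*=0$ and only one ray is active.
\end{enumerate}
Moreover, for the rays $r,r'$ attached to $(k_*,Tn_*)$, we have $T_r<T_{r'}$, and the integer
\[
\Gamma=-\big(q_r\cdot(k_*-\ell_r-\ell_{r'})\big)\big(q_{r'}\cdot(Q_{r'}n_*-k_*)\big)
\]
is not zero.
\end{lem}

\begin{proof}
Choose the $Q_r$ independently and uniformly, from $[3Q,4Q]$ for the first ray of a pair and from $[Q,2Q]$ for the second. Write $\gamma_*=(k_*,Tn_*)$. Then
\[
k=k_*+\sum(i_r+B'j_r)Q_rq_r,\qquad \eta/T=n=n_*+\sum i_rq_r .
\]
The vector $n$ does not depend on the $Q_r$, and $i_r+B'j_r\neq0$ for an active ray. So $k\cdot\nu$ is a nonconstant affine function of the $Q_r$ with integer coefficients. The same is true of the two factors of $\Gamma$.

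Suppose that $n\neq0$ and that $k\wedge n$ vanishes identically in the $Q_r$. Then $k_*$ and every active $q_r$ are parallel to $n$. Hence just one ray $r$ is active, and $k_*=0$. Also $n_*=n-i_rq_r$ lies in $\cP$ and is parallel to $q_r$, so $n_*=0$.

Each of the tame number of conditions therefore fails with probability at most a tame constant divided by $Q$. A sufficiently large tame $Q$ works.
\end{proof}

\subsection{Echo chains}
Put $\kappa=T^{-1/4}$. On each ray we want the \emph{main pulse}
\[
\kappa T^{-1}R_1\chi(R_1(t-T_r))\,\na(2\cos\ell_r\cdot x),\qquad R_1=2K'\max_r|\ell_r| .
\]
To generate it we place in the profile the \emph{pump}
\[
T^{-1/10}\,w_r(\pi_rv)\,\zeta(\ell_r\cdot v/R_2)\,2\cos(B'\ell_r\cdot z),\qquad R_2=T^{1/(20N)} .
\]
Here $\pi_r$ is the orthogonal projection onto $\ell_r^\perp$. The function $w_r$ is a rotation of a fixed real Schwartz function with integral one and Fourier support in the unit disc, and $\zeta\in C_c^\infty(\R)$ equals one near zero. The pumps are $\cO(T^{-1/20})$ in $\cX$. Without the weight in $\ell_r\cdot v$ they are $\cO(T^{-1/10})$.

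\begin{lem}\label{chains}
If $B$ is large in terms of $M$, there are a tame sum $E^{\rm I}$ of pulses at times in $[T^{1-o(1)},T/4]$ and a function $\bg_0'(v)=\bg_0+\cO(T^{-1})$ with the following properties. The field $E^{\rm I}$ consists of the main pulses and of pulses of strength $\kappa T^{-9/10}$ with frequencies in the lattices $\Z\mathbf a_r+\Z\mathbf b_r$. The solution of $L_{E^{\rm I}}F=0$ whose incoming profile is $\bg_0'$ plus the pumps has field $E^{\rm I}+\cO(T^{-M})$ on $[T^{1/2},T/2]$. Its final packet of frequency zero is $h_0+\cO(T^{-M})$.
\end{lem}

\begin{proof}
Start with the main pulses and $\bg_0'=h_0$. We improve this choice in $4M$ rounds. In each round we expand the solution by Lemma \ref{pulse}(b), one pulse time after another, keeping terms with at most $4M+4$ factors. Distinct pulse times are $T^{1-o(1)}$ apart. The integers $i_r,j_r$ that occur are bounded in terms of $M$ alone. We take $B$ so large that Lemma \ref{generic} covers these frequencies, sums of two of them, and their translates by $\mathbf a_r+\mathbf a_{r'}$ with either sign.

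\emph{Step 1: the form of the errors.}
By Lemma \ref{generic}, a packet contributes to the field on $[T^{1/2},T/2]$ only if its frequency is $(j\ell_r,j\ell_r\tau)$ for a single ray $r$, with $T^{1-o(1)}\leq\tau\leq T/4$. Two such frequencies on different rays have different times $\tau$, since otherwise their sum would violate Lemma \ref{generic}(b). So the pulses at any one time belong to one ray.

Consider a packet which, just before a time $\tau>0$, is resonant at $\tau$ or has frequency zero. Suppose that it descends from the pump on a ray $s$. Its component on that ray is no longer $\pm\mathbf b_s$. So at some earlier time it received pulses of that ray with nonzero total wave vector. By Lemma \ref{pulse}(c) its envelope decays rapidly in $\ell_s\cdot v$. It is therefore Schwartz, with bounds independent of $R_2$. If the packet descends from $\bg_0'$ and is resonant on the ray $r$, the same argument gives rapid decay in $\ell_r\cdot v$. In all cases Lemma \ref{pulse}(d) applies.

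It follows that, apart from its mean, $\na\cdot E^{\rm I}-\rho$ is a tame sum of terms $d(t-\tau)e^{ij\ell_r\cdot x}$ with $d$ Schwartz. Suppose that these terms and the error in the final zero mode are $\cO(\mu)$. Initially $\mu=\kappa/T$.

\emph{Step 2: the correction.}
Subtract the error in the zero mode from $\bg_0'$. For each term with $j>0$, add the pulse
\[
\na\big(\varphi(t-\tau')e^{i(j+B')\ell_r\cdot x}\big),\qquad\tau'=\frac{j\tau}{j+B'} .
\]
Its frequency is $(j\ell_r,j\ell_r\tau)+\mathbf b_r$. Let it act once on the half of the pump with frequency $-\mathbf b_r$, for which $\xi=B'\ell_r\tau'$. The resulting envelope decays rapidly in $\ell_r\cdot v$, so $\zeta$ may be replaced by $1$. By \eqref{A} its density is
\[
2\pi B'|\ell_r|\,T^{-1/10}\tau'\,\varphi\Big(\frac{j(t-\tau)}{j+B'}\Big)e^{ij\ell_r\cdot x},
\]
with a relative error $\cO(T^{-1})$. Choose $\varphi$ so that this equals $d(t-\tau)e^{ij\ell_r\cdot x}$. The new pulse has strength $T^{1/10}\mu\leq\kappa T^{-9/10}$.

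\emph{Step 3: the new errors.}
The charge of the new pulse is $\cO(T^{-9/10}\mu)$. So is every term that contains it and descends from $\bg_0'$, because the first factor of such a term has $\xi=0$. Acting alone on the other half of its pump, the new pulse gives a packet whose resonance time precedes $\tau'$. Acting alone on another pump, it gives two active rays. Neither case produces a density or a zero mode. All remaining terms from the pumps contain a further pulse and are $\cO(\kappa\mu)$. The change of $\bg_0'$ also causes errors $\cO(\kappa\mu)$. Each round thus gains a factor $\kappa$.
\end{proof}

\subsection{Delivering the incoming state}
We keep $E^{\rm I}$ fixed and add further packets to the incoming profile. Their descendants have $\gamma_*\neq0$ in \eqref{freq}. By Lemma \ref{generic} they have negligible density on $[T^{1/2},T/2]$, so they do not disturb Lemma \ref{chains}. After the last pulse, a descendant has $k\in\cP$ only if no ray is active.

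For $|v|\leq2K'$, Lemma \ref{pulse}(a) shows that the main pulse on the ray $r$ multiplies a packet by
\begin{equation}\label{mult}
\exp\big(-i\kappa T^{-1}\xi\cdot\na(2\cos\ell_r\cdot y)\big),
\end{equation}
up to $\cO(T^{-1})$. The other pulses act as the identity up to $\cO(T^{-1})$. The Fourier coefficients of \eqref{mult} do not depend on $v$.

\emph{The main wave.}
It follows that a packet of frequency $(pe_1,0)$ supported in $|v|\le K$ returns to that frequency multiplied by a constant $\Xi_p=1+\cO(\kappa)$, up to $\cO(T^{-1})$. We take $\bg_p/(c_p\Xi_p)$ as the incoming envelope. The final envelope is then $W_p=\bg_p/c_p+\cO(T^{-1})$. It is supported in $|v|\leq K$, since all terms of the expansion are differential operators. Let $D_p$ be given by Lemma \ref{reflect}.

\emph{The seeds.}
For $\gamma_*=(k_*,Tn_*)\in\mathcal F$, let $u_*=\cO(T^{-1})$ be the envelope at $\gamma_*$ in $H-h_0+\sum D_pe^{-ipTv_1}$. Insert a packet, the \emph{seed}, at the frequency
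\[
\gamma_*-\mathbf a_r-\mathbf a_{r'}=(k_*-\ell_r-\ell_{r'},0).
\]
Its only descendant in $\cP$ has frequency $\gamma_*$. The coefficient of $e^{i\ell_r\cdot y}$ in \eqref{mult} is $\kappa T^{-1}\xi\cdot\ell_r+\cO(\kappa^2)$. Hence, for $|v|\le2K'$, the map from the envelope of the seed to that of this descendant is a differential operator $\kappa^2\Gamma+\cO(\kappa^3)$.

We take the envelope of the seed in the form $s(v^\cP)w_0(v\cdot\nu)$, where $v^\cP$ is the projection on $\cP$. The Schwartz function $w_0$ is fixed, has nonzero integral, and has Fourier support so small that $|\eta\cdot\nu|\leq1$. We may assume that it is negligible beyond the range $|v|\le K'$. A finite Neumann series gives $s=\cO(T^{-1/2})$, supported in $|v^\cP|\leq K'$, such that the delivered envelope and $u_*$ have the same integral along every line $v+\R\nu$, up to $\cO(T^{-M})$.

This is all we need. A packet in $\cP$ with zero integral along those lines keeps that property under $E^{\rm II}$. It contributes neither to the density nor to the marginal.

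\subsection{Proof of Proposition \ref{approx}}
Put $\Xi_p=1$ for $|p|>K$, and define
\[
\bg^T=\bg_0'+\sum_{p\neq0}\frac{\bg_p}{c_p\Xi_p}e^{ipz_1}+\bg^o+\text{pumps}+\text{seeds}.
\]
For small $\theta$ and large $T$, Lemma \ref{final} applies to $\sM\bg^T$ and gives an axial field $E^0$. Let $E^a=E^0+E^{\rm I}+E^{\rm II}$, where $E^0$ is cut off smoothly before time $T^{1/2}$ and truncated to degree $T$, and each pulse is cut off to $|t-\tau|\leq T^{1/2}$. These changes are negligible. Let $F^a$ solve $L_{E^a}F^a=0$ and have profile $\bg^T$ at $t=T^{1/2}$.

Property (A1) is clear. For (A2), apply (T1) on the three intervals separated by $T^{1/2}$ and $T/2$. Then apply (T2), noting that the inhomogeneous part of $\bg^T$ is Schwartz with polynomial bounds. The exponents do not depend on $M$. Consequently an error $\cO(T^{-M})$ in the envelopes is $O(T^{-M+C_j})$ in $\|\cdot\|_j$, with $C_j$ independent of $M$.

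As $T\to\infty$ and then $\theta\to0$, we have $\bg^T\to\bg$. Lemma \ref{final} and (T4) give (A4), once $\theta$ is fixed small enough.

We check Poisson's equation, up to errors of the size just described.

On $[t_0,T^{1/2}]$ the field is axial and the marginal solves the one-dimensional system. The remaining components have no density, by (T3). Indeed $|\eta^\perp|<t_0$ for $\bg^o$, and $|\eta|\leq2$ for the pumps up to a negligible error. For the seeds, $|\eta\cdot\nu|\leq1$ and $k\cdot\nu\neq0$.

On $[T^{1/2},T/2]$ we use Lemma \ref{chains}.

On $[T/2,t_1]$ we split the solution. After a negligible change, the part with $k\notin\cP$ has Fourier support in $|\eta\cdot\nu|\leq\frac T3|k\cdot\nu|$, by Lemma \ref{generic}(a). The field $E^{\rm II}$ preserves this support. So this part has no density and is outgoing at $t_1$. The part with $k\in\cP$ may be replaced by the solution with incoming state
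\[
H+\sum_{p\neq0}(W_pe^{ipy_1}+D_p)e^{-ipTv_1}.
\]
The term $H$ generates $E^{\rm II}$, by Lemma \ref{charge}. In the other terms the mode $k$ oscillates in $v$ with frequency $-pTe_1-k\sigma$. Its density is negligible unless $k^\perp=0$ and $|\sigma|\geq T^{1/2}$. In that case the term is the main wave before the mirror or \eqref{refl} after it. These are resonant only at the times $0$ and $2T$.

By Lemmas \ref{charge} and \ref{reflect}, the marginal at $t_1$ is $g(-(x_1+v_1T/2),v_1)$ up to the same errors. By Lemma \ref{ref} this differs negligibly from $\sM G(-T/2)$, and we correct the difference with $\sX$. A mode with $k\in\cP$ and $k^\perp\neq0$ has at time $t_1$ the transverse velocity frequency $-k^\perp T/2$. Cutting its envelope to frequencies at most $T^{1/2}$ makes it exactly outgoing. These changes define $F^{\rm err}$.

We have proved the proposition with errors $O(T^{-M+C_j})$, for every fixed $M$. Letting $M\to\infty$ sufficiently slowly with $T$ gives (A3) and preserves the other properties. \qed

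\section{Shadowing by fast beams}

\begin{prop}\label{shadow}
Assume {\rm(A1)--(A3)} and fix $m\geq2$. For large $T$ there is a smooth solution $F'$ of \eqref{VP} on $I$ such that $F'(t_1)$ is outgoing, $\sM F'(t_1)=\sM G(-T/2)$, and $\|F'(t_0)-F^a(t_0)\|_m\leq1/T$.
\end{prop}

Put $\lambda=T^{\omega(T)}$, where $\omega\to\infty$ so slowly that the errors in (A3) are $O(\lambda^{-\infty})$. \emph{In this section, ``tame'', ``negligible'' and $\cO$ refer to $\lambda$.} Every power of $T$ is now tame. We write $L=L_{E^a}$ and solve all equations backward from $t_1$, with zero data unless stated otherwise.

An \emph{envelope} is a function with tame bounds for all its derivatives, including those in time. If it depends on $v$, the bounds carry either the weight $\jp v^N$ or, for a \emph{beam at $v_*$}, every power of $\jp{v-v_*}$. By (A2), (T1) and (T2),
\begin{equation}\label{env}
\parbox{0.82\textwidth}{if $h$ is an envelope vanishing near $t_1$, the solution of $(L-i\Omega)u=h$ is an envelope of the same kind, uniformly in $\Omega\in\R$.}
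\end{equation}
For a field $\cB$, define $\cK_\Omega\cB=\rho[u]$, where $(L-i\Omega)u=-\cB\cdot\na_vF^a$. Fix the constants
\[
C_0=2N+6,\qquad n=6C_0,\qquad u_0=\lambda^{-N-3},\qquad\varrho=\lambda^{-5C_0}.
\]
Let $Y$ be the space of real gradient fields in $C(I;C^m(\T^3))$. Schauder estimates and interpolation give
\begin{equation}\label{gain}
\|\cN\rho\|_{C^m}\lesssim\|\rho\|_{C^{m-1}}^{1/2}\|\rho\|_{C^m}^{1/2}.
\end{equation}

\subsection{Rapidly varying fields}
The first two lemmas say that the plasma responds only weakly to fields of high frequency.

\begin{lem}\label{filter}
There are a tame $\Lambda$ and a linear operator $\Pi$ on $Y$ such that $\|\cN\cK_0(1-\Pi)\|_{Y\to Y}\leq\frac12$. If $\|U\|_Y\leq1$, then $\Pi U$ is an envelope with modes $|k|\leq\Lambda$, and it vanishes for $t\geq t_1-1/\Lambda$.
\end{lem}

\begin{proof}
Extend $U$ by zero and mollify it at scale $1/\Lambda$ in $t$ and $x$, using in $x$ a Jackson kernel of degree at most $\Lambda$. Then multiply by a cutoff at that scale near $t_1$. For $\|U\|_Y\leq1$ this gives $(1-\Pi)U=U_1+\pa_tU_2$, with $U_2(t_1)=0$ and
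\[
\|U_1\|_{C^{m-1}}+\|U_2\|_{C^m}\lesssim\Lambda^{-1}.
\]
The response to $\pa_tU_2$ is $-U_2\cdot\na_vF^a+u'$, where
\[
Lu'=(v\cdot\na_xU_2)\cdot\na_vF^a-U_2\cdot\na_xF^a .
\]
The term $U_2\cdot\na_vF^a$ has no density. So $\cK_0(1-\Pi)U$ is at most $A/\Lambda$ in $C^{m-1}$ and at most $A$ in $C^m$, with $A$ tame and independent of $\Lambda$. Use \eqref{gain} and take $\Lambda$ to be a large multiple of $A^2$.
\end{proof}

\begin{lem}\label{fast}
Let $\Omega\in\{\lambda,2\lambda\}$, and let $D(t,x)$ be an envelope vanishing near $t_1$. Then $\mathcal S_\Omega D:=\sum_{j<n}(\cN\cK_\Omega)^j\cN D$ is an envelope vanishing near $t_1$, and
\[
\mathcal S_\Omega D=\cN D+\cO(\lambda^{-1}),\qquad \mathcal S_\Omega D-\cN(D+\cK_\Omega\mathcal S_\Omega D)=\cO(\lambda^{-n}).
\]
\end{lem}

\begin{proof}
In the definition of $\cK_\Omega\cB$, the function $u$ is an envelope by \eqref{env}. So $i\Omega u=Lu+\cB\cdot\na_vF^a$ is an envelope with weight $\jp v^{N-1}$. Hence $\cK_\Omega=\cO(\lambda^{-1})$ on envelopes.
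\end{proof}

\subsection{Beams}
Let $\varpi^1=(1,2^{1/3},2^{2/3})$ and $\varpi^2=(1,3^{1/3},3^{2/3})$. The nine products $\varpi^1_i\varpi^2_j$ are linearly independent algebraic integers in a field of degree nine. Taking norms, we find for nonzero integer vectors $\ell$ and matrices $(a_{ij})$ that
\begin{equation}\label{dioph}
|\ell\cdot\varpi^\iota|\gtrsim|\ell|^{-2}\quad(\iota=1,2),\qquad\Big|\sum a_{ij}\varpi_i^1\varpi_j^2\Big|\gtrsim|a|^{-8}.
\end{equation}
Let $q\in\Z^3$ be tame with $q_3\neq0$, and put $v_*=v_q^\iota=\lambda\varpi^\iota/(q\cdot\varpi^\iota)$. Then $q\cdot v_*=\lambda$ and $|v_*|=\cO(\lambda)$. By \eqref{dioph}, for $j\in\{0,1\}$,
\begin{equation}\label{nonres}
|k\cdot v-j\lambda|\geq\lambda^{1-o(1)}\jp k^{-2}\qquad\text{if }k\neq jq,\ \ |k|\leq\lambda^{1/10},\ \ |v-v_*|\leq\lambda^{1/2}.
\end{equation}
A beam at $v_*$ is negligible outside the ranges of $k$ and $v$ in \eqref{nonres}.

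Let $d(t)$ be an envelope vanishing near $t_1$. Extend it, by a fixed linear procedure, to an envelope supported in $(t_0-1,t_1)$. Set
\[
b^0=\frac{|q_3|}{2\pi}e^{iq\cdot x}\,w(v_1-v_{*1},v_2-v_{*2})\int d(s)e^{-i(q\cdot v-\lambda)(t-s)}ds .
\]
This is a beam at $v_*$ with density $d(t)e^{iq\cdot x}$, and $e^{-i\lambda t}b^0$ solves the free transport equation. At $t=t_1$ its Fourier transform is supported where $\xi_3/q_3<0$. So $b^0(t_1)$ is outgoing and has zero marginal. Let $\mathcal A_q^\iota d$ be the solution of $(L-i\lambda)b=0$ with $b(t_1)=b^0(t_1)$.

\begin{lem}\label{beam}
Let $b=\mathcal A_q^\iota d$.
\begin{enumerate}[(a)]
\item We have $b=b^0+\cO(\lambda^{-1})$ as beams at $v_*$, and $b=b^0$ on $[t_1-1,t_1]$. Up to $\cO(\lambda^{-n})$, the modes of $b$ lie within $2nT$ of $q$.
\item Let $\cB$ be an envelope vanishing near $t_1$, and let $Lu=-\cB\cdot\na_v\bar b$. Apart from its mean, $\rho[u]=\cO(\lambda^{-2})$. If $\cB$ has no mode $q$, the modes $k\neq0$ of $\rho[u]$ are
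\[
\rho[u]_k=\frac{i\,k\cdot\cB_{q+k}}{(k\cdot v_*)^2}\,\bar d+\cO(\lambda^{-3}).
\]
\end{enumerate}
\end{lem}

\begin{proof}
Consider $(L-ij\lambda)u=h$, where $j\in\{0,1\}$ and $h$ is a beam at $v_*$ which vanishes near $t_1$ and has no mode $jq$. Truncate $h$ to the ranges in \eqref{nonres} and divide its $k$-th mode by $i(k\cdot v-j\lambda)$. This gives $u^1=\cO(\lambda^{-1})$, and leaves the source $-(\pa_t+E^a\cdot\na_v)u^1=\cO(\lambda^{-1})$. By \eqref{env}, $u=\cO(\lambda^{-1})$.

The source for $b-b^0$ is $-E^a\cdot\na_vb^0$. It has no mode $q$, since $E^a$ has mean zero. This gives the first claims of (a). To continue the expansion, solve for the mode $q$ by integrating in time, which again leaves a source without that mode. Every two steps gain a factor $\lambda^{-1}$ and widen the spectrum by at most $2T$. This proves (a).

For (b), let $h=-\cB\cdot\na_v\bar b$. We have $u=\cO(1)$, and for $k\ne0$
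\[
u_k=\frac{h_k-\pa_tu_k-(E^a\cdot\na_vu)_k}{ik\cdot v}=\cO(\lambda^{-1}).
\]
Integrate in $v$. The terms $h$ and $E^a\cdot\na_vu$ are divergences in $v$, so each gains a factor $\lambda^{-1}$ on integration by parts. Substituting the same formula once more into the term $\pa_tu_k$ shows that this term contributes $\cO(\lambda^{-3})$. Hence
\[
\rho[u]_k=\int\frac{h_k}{ik\cdot v}dv+\cO(\lambda^{-2}|u|)+\cO(\lambda^{-3})=\cO(\lambda^{-2}),
\]
where $|u|$ stands for the size of $u$ as a beam. If $\cB$ has no mode $q$, then $\cB\cdot\na_v\bar b^0$ has no mode zero, and $u=\cO(\lambda^{-1})$ by the first paragraph. Replace $b$ by $b^0$ in the integral, integrate by parts, and expand $(k\cdot v)^{-2}$ at $v_*$.
\end{proof}

We now build a beam with almost no density, which converts fast fields into slow charges. Let $q_0=(L_1,L_1^2,L_1^3)$, with $L_1\geq10(\Lambda^2+n^2T)$ a tame integer. Let $\chi_0(t)$ be an envelope which vanishes near $t_1$ and equals one for $t\leq t_1-1/\Lambda$.

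By Lemma \ref{beam}(a), the density of $\mathcal A^1_{q_0}\chi_0-\mathcal A^2_{q_0}\chi_0$ is $\cO(\lambda^{-1})$ and vanishes on $[t_1-1,t_1]$. Cancel each of its modes near $q_0$ by a beam $\mathcal A^1_q$, and repeat $n$ times. The modes used stay within $2n^2T$ of $q_0$, so $q_3\neq0$ for all of them. We obtain a tame sum of beams
\begin{equation}\label{conv}
Z=\mathcal A^1_{q_0}\chi_0-\mathcal A^2_{q_0}\chi_0+\sum\mathcal A^1_q\big(\cO(\lambda^{-1})\big),\qquad\rho[Z]=\cO(\lambda^{-n}).
\end{equation}
For $0<|k|\leq\Lambda$ put
\[
\varkappa_k=\frac{k\cdot(q_0+k)}{|q_0+k|^2}\Big(\frac1{(k\cdot v^1_{q_0})^2}-\frac1{(k\cdot v^2_{q_0})^2}\Big).
\]
We have $|k\cdot q_0|\geq L_1>|k|^2$, and $k$ is not parallel to $q_0$. So neither of the matrices $k_iq_{0j}\pm k_jq_{0i}$ vanishes, and \eqref{dioph} gives $\varkappa_k^{-1}=\cO(\lambda^2)$.

\subsection{Proof of Proposition \ref{shadow}}
Let $F^b=F^a+2u_0\Re(e^{-i\lambda t}Z)$. Then $LF^b=0$ and $F^b-F^a=\cO(\lambda^{-3})$ in $\cX$.

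\emph{Step 1: an approximate right inverse.}
Given $U\in Y$ with $\|U\|_Y\leq\varrho$, define
\[
d_k=-\frac{(\na\cdot\Pi U)_k}{2u_0\varkappa_k},\qquad b=\sum_{0<|k|\leq\Lambda}\mathcal A^1_{q_0+k}d_k,\qquad\cB_1=\mathcal S_\lambda\rho[b].
\]
These are $\cO(\lambda^2\varrho/u_0)$. Solve
\[
Lu_s=-u_0\cB_1\cdot\na_v\bar Z,\qquad(L-2i\lambda)u_f=-u_0\cB_1\cdot\na_vZ,
\]
and put $\cB_2=\mathcal S_{2\lambda}\rho[u_f]=\cO(\lambda^2\varrho)$.

Up to a relative error $\cO(\lambda^{-1})$, the field $\cB_1$ equals $\cN\sum d_ke^{i(q_0+k)\cdot x}$, which has no mode $q_0$. By Lemma \ref{beam}(b) and \eqref{conv}, apart from its mean, $\rho[u_s]=u_0\sum\varkappa_kd_ke^{ik\cdot x}+\cO(\lambda^{-1}\varrho)$. That is,
\begin{equation}\label{beat}
2\Re\cN\rho[u_s]=-\Pi U+\cO(\lambda^{-1}\varrho).
\end{equation}
Now set
\[
\cE=(1-\Pi)U+2\Re\big(e^{-i\lambda t}\cB_1+e^{-2i\lambda t}\cB_2\big).
\]
Let $F^1$ solve $LF^1=-\cE\cdot\na_vF^b$ with $F^1(t_1)=2\Re(e^{-i\lambda t_1}b(t_1))$. In $C(I;C^m)$,
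\begin{align*}
\rho[F^1]={}&\cK_0(1-\Pi)U+2\Re\rho[u_s]+2\Re\big(e^{-i\lambda t}(\rho[b]+\cK_\lambda\cB_1)\big)\\
&+2\Re\big(e^{-2i\lambda t}(\rho[u_f]+\cK_{2\lambda}\cB_2)\big)+\cO(u_0\lambda^2\varrho).
\end{align*}
The last term is the action of $(1-\Pi)U$ and $\cB_2$ on $u_0Z$. Lemmas \ref{filter} and \ref{fast} and the identity \eqref{beat} give
\begin{equation}\label{lin}
\|\cE-\cN\rho[F^1]-U\|_Y\leq\tfrac12\varrho+\cO(\lambda^{-1}\varrho).
\end{equation}
The beams lie at $|v|=\cO(\lambda)$. Therefore $\|\cE\|_Y+\sup_I\|F^1\|_m\leq\lambda^{C_0}\varrho$.

\emph{Step 2: the nonlinear remainder.}
Let $F_U$ solve $L_{E^a+\cE}F_U=0$ with $F_U(t_1)=F^b(t_1)+F^1(t_1)+F^{\rm err}$. The flow of $E^a+\cE$ has tame derivatives up to order $m$. Indeed, after conjugation by the flow of $E^a$, its vector field is $\cO(\lambda^{-4C_0})$ in $C^m$.

Put $F^2=F_U-F^b-F^1$. Then
\[
L_{E^a+\cE}(F_U-F^b)=-\cE\cdot\na_vF^b,\qquad L_{E^a+\cE}F^2=-\cE\cdot\na_vF^1 .
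\]
These give $\|F^2\|_m\leq\lambda^{C_0+1}\varrho$ and $\|F^2\|_{m-1}\leq\lambda^{2C_0+1}\varrho^2$. By \eqref{gain}, $\|\cN\rho[F^2]\|_Y\lesssim\lambda^{1-C_0}\varrho$. By (A3) and \eqref{conv}, $E^a-\cN\rho[F^b]=o(\varrho)$ in $Y$.

\emph{Step 3: the fixed point.}
By \eqref{lin} and Step 2, the map
\[
U\longmapsto U-\big(E^a+\cE-\cN\rho[F_U]\big)
\]
sends the ball $\|U\|_Y\leq\varrho$ into itself. Its image is precompact. Indeed, for fixed $\lambda$ the field $U-\cE$ is bounded in $C^\infty$, while $\cN\rho[F_U]$ is bounded in $C^{m,1/2}$ and Lipschitz in time with values in $C^0$. The map is continuous into $C(I;C^0)$, by the continuous dependence of flows, and hence into $Y$ by compactness. Schauder's theorem gives a fixed point.

For this $U$, the function $F'=F_U$ solves \eqref{VP}. It is smooth, by elliptic regularity and the smoothness of its data. At $t_1$ it is $F^a(t_1)+F^{\rm err}$ plus beams which are outgoing and have zero marginal. Finally, $\|F'(t_0)-F^a(t_0)\|_m=\cO(\lambda^{-3})\leq1/T$. \qed

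\section{Infinitely many mirrors and the failure of damping}

\begin{proof}[Proof of Proposition \ref{step}]
Prepare $F$ by Lemma \ref{prep}, with time translated so that $\tau=0$. Propositions \ref{approx} and \ref{shadow} give, for arbitrarily large $T$, a solution $F'$ on $[t_0,3T/2]$ with $F'(t_0)$ as close to $F(t_0)$ as we wish. By (T5) it extends back to the initial time and stays close to $F$ up to $t_0$.

For $t\geq3T/2$, define $F'$ by transport with the axial field $E_G(t-2T)$. Its marginal is $\sM G(t-2T)$, because the two agree at $t=3T/2$. Since $F'(3T/2)$ is outgoing, (T3) shows that its density is that of $G(t-2T)$. So $F'$ solves \eqref{VP}, and it repeats $G$ with centre $2T$ from time $3T/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
We may assume that $m\geq N$ and $\delta\leq\frac12\epsilon c_N$. Start with $F_0=G$ and $\tau_0=0$. Given $F_j$ with centre $\tau_j$, Proposition \ref{step} provides $F_{j+1}$ with a centre $\tau_{j+1}\geq\tau_j+1$ such that
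\[
\sup_{0\leq t\leq\tau_j+j+1}\|F_{j+1}(t)-F_j(t)\|_{m+j}\leq2^{-j-1}\delta_j ,
\]
and such that $F_{j+1}$ repeats $G$ from time $\tau_{j+1}-j-1$. Here $\delta_j\leq\delta$ is so small that the fields differ by at most $2^{-j}$ in $C^j$ on the same interval.

The sequence converges in every norm, locally uniformly in time, to a smooth solution $F$. For $|t|\leq j$ the field of $F_j$ at time $\tau_j+t$ is exactly $E_G(t)$. Therefore $\|E(\tau_j+t)-E_G(t)\|_{C^j}\leq2^{1-j}$. The lower bound for $E$ follows from Lemma \ref{ref}.

We have $\|F(0)-G(0)\|_m\leq\delta$, and so $\|F(0)-f^0\|_N\leq C\epsilon$. Since $G(0)\geq\frac12\epsilon c_N\jp v^{-N}$, we get $F(0)\geq0$, and the sign is transported. Each $F_j$ eventually has the marginal of a translate of $G$. So $F$ has the mass of $G$, which is that of $f^0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C1}]
Choose $t^*$ and $k\neq0$ such that the mode $ke_1$ of $\rho[G(t^*)]$ is not zero, and put $t_j=\tau_j+t^*$. Conservation of energy bounds $\iint|v|^2F$ uniformly in time, and $F\geq0$. So for a fixed, sufficiently wide cutoff $\zeta_0\in C_c^\infty(\R^3)$, the quantity
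\[
J(t)=\iint F(t)e^{-ikx_1}\zeta_0(v)\,dxdv=\iint f(t,z,v)e^{-ikz_1-ikv_1t}\zeta_0(v)\,dzdv
\]
satisfies $|J(t_j)|\geq c>0$ for large $j$. By the same approximation, $|J(\tau_j+t)|\leq c/2$ for a large fixed $t$ and large $j$, because $E_G$ decays. Hence $F(t)$ has no limit in distributions.

The test function in the second integral has $H^{-s}$ norm $O(t^{-s})$. This gives $\|f(t_j)\|_{H^s}\geq c_st_j^s$. If $f(t)$ converged in $L^q$, the Riemann--Lebesgue lemma would give $J(t)\to0$, which is false.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AS} A. Agrachev and A. Sarychev, \emph{Navier--Stokes equations: controllability by means of low modes forcing}, J. Math. Fluid Mech. 7 (2005).
\bibitem{B} J. Bedrossian, \emph{Nonlinear echoes and Landau damping with insufficient regularity}, Tunis. J. Math. 3 (2021), 121--205.
\bibitem{BMM} J. Bedrossian, N. Masmoudi and C. Mouhot, \emph{Landau damping: paraproducts and Gevrey regularity}, Ann. PDE 2 (2016); arXiv:1311.2870.
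\bibitem{CM} E. Caglioti and C. Maffei, \emph{Time asymptotics for solutions of Vlasov--Poisson equation in a circle}, J. Stat. Phys. 92 (1998).
\bibitem{CC} C. W. Clenshaw and A. R. Curtis, \emph{A method for numerical integration on an automatic computer}, Numer. Math. 2 (1960).
\bibitem{Gl} O. Glass, \emph{On the controllability of the Vlasov--Poisson system}, J. Differential Equations 195 (2003).
\bibitem{GOM} R. W. Gould, T. M. O'Neil and J. H. Malmberg, \emph{Plasma wave echo}, Phys. Rev. Lett. 19 (1967).
\bibitem{GNR} E. Grenier, T. T. Nguyen and I. Rodnianski, \emph{Landau damping for analytic and Gevrey data}, Math. Res. Lett. 28 (2021).
\bibitem{GNR2} E. Grenier, T. T. Nguyen and I. Rodnianski, \emph{Plasma echoes near stable Penrose data}, arXiv:2004.05984.
\bibitem{IPWW} A. D. Ionescu, B. Pausader, X. Wang and K. Widmayer, \emph{Nonlinear Landau damping and wave operators in sharp Gevrey spaces}, arXiv:2405.04473.
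\bibitem{LZ} Z. Lin and C. Zeng, \emph{Small BGK waves and nonlinear Landau damping}, Comm. Math. Phys. 306 (2011).
\bibitem{Luo} Y. Luo, \emph{Infinitely many plasma echo cascades and Sobolev norm divergence at the Gevrey-3 threshold}, arXiv:2611.25540.
\bibitem{MGS} J. Martin, B. Georgeot and D. L. Shepelyansky, \emph{Loschmidt cooling by time reversal of atomic matter waves}, arXiv:0710.4860.
\bibitem{MV} C. Mouhot and C. Villani, \emph{On Landau damping}, Acta Math. 207 (2011), 29--201.
\bibitem{ZZ} W. Zhao and R. Zi, \emph{Stability of plasma echo growth and the sharp Sobolev stability threshold for the Vlasov--Poisson--Landau equation}, arXiv:2611.20080.
\bibitem{Z} C. Zillinger, \emph{On echo chains in Landau damping: traveling wave-like solutions and Gevrey 3 as a linear stability threshold}, Ann. PDE 7 (2021).
\end{thebibliography}

\end{document}
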